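\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\title{Hilbert's Third Problem in Even Dimensions: The Euclidean Comodule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tP}{\widetilde{\mathcal{P}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\tPt}{\widetilde{Pt}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\had}{had}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
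\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
We prove that volume and the Dehn invariants classify polytopes up to scissors congruence in every Euclidean space of even dimension. In odd dimensions the same holds after multiplying by an interval, and it holds without this step for polytopes with algebraic vertices. We also determine the image of the Dehn invariants in all dimensions, and disprove the Higher Dehn--Sydler--Jessen Conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Scissors congruence asks when one polytope can be cut into finitely many pieces and reassembled, by isometries, into another. For Euclidean space $E^n$ the answer is encoded in the scissors congruence group $\cP(E^n)$. This is the lowest homotopy group of the scissors congruence $K$-theory spectrum $K(E^n)$, which we always take with respect to the full isometry group $I(E^n)$.

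The modern form of Hilbert's Third Problem asks whether volume and the Dehn invariants separate the elements of $\cP(E^n)$. Sydler \cite{Syd} proves that they do for $n=3$, and Jessen \cite{Jes72} proves it for $n=4$. The problem has remained open in every dimension $n\geq 5$; see \cite{Mal,KKMMW2}.

Klang, Kuijper, Malkiewich, Mehrle, and Wittich \cite{KKMMW2} lift the Dehn invariants to spectra. Their main theorem makes $\mathcal E=\bigvee_n K(E^n)$ a comodule algebra over the spectral Sah algebra of \cite{KKMMW1}, and they identify the coaction on $\pi_0$ with the classical one. Their Higher Dehn--Sydler--Jessen Conjecture predicts that the coaction, followed by the volume trace of \cite{BGMMZ}, is an injection
\begin{equation}\label{eq:higher}
K_m(E^n)\longrightarrow \bigoplus_{0\leq c\leq n}\ \bigoplus_{i+j=m} H_i(I(E^{n-c});\R)\otimes_\Z \widetilde K_j(S^{c-1}).
\end{equation}
The case $m=0$ is Hilbert's Third Problem. In this paper we compute the comodule $\pi_0\mathcal E$, apart from one summand in each odd dimension, and we show that the conjecture fails on $\pi_2$.

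To state the computation, let $\tP(S^{p-1})$ be the reduced spherical scissors congruence group. For $m=0$, the components of \eqref{eq:higher} are the Dehn invariants
\[ D_p\colon \cP(E^n)\to \R\otimes_\Z\tP(S^{p-1}),\qquad [P]\mapsto \sum_{\codim F=p}\vol(F)\otimes[\lk F]. \]
Here $P$ is convex, $F$ runs over its faces, and $\lk F$ is the link of $F$. The map $D_0$ is the volume. It is classical that $\cP(E^n)$ is a direct sum of real vector spaces $\cP_p(E^n)$, for $p$ even and $0\leq p<n$, on which dilation by $\lambda>0$ acts as $\lambda^{n-p}$. The map $D_p$ vanishes on every summand except $\cP_p(E^n)$.

Write $\Omega^i$ for the K\"ahler differentials $\Omega^i_{\R/\Q}$. For an angle $\theta$, put $d\theta=\cos\theta\, d(\sin\theta)-\sin\theta\, d(\cos\theta)\in\Omega^1$. Summing over the edges $e$ of a spherical simplex $\sigma$, with lengths $\theta_e$, we get a map
\[ \nabla\colon \R\otimes_\Z\tP(S^{p-1})\to\Omega^1\otimes_\Z\tP(S^{p-3}),\qquad \ell\otimes[\sigma]\mapsto\sum_e \ell\, d\theta_e\otimes[\lk e]. \]
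It is one component of the coproduct of the Sah algebra, followed by $\ell\otimes\theta\mapsto\ell\,d\theta$.

\begin{lettertheorem}\label{thm:A}
Let $p\geq 2$ be even. For $n\geq p+2$ the sequence
\[ 0\longrightarrow \cP_p(E^n)\xrightarrow{\ D_p\ }\R\otimes_\Z\tP(S^{p-1})\xrightarrow{\ \nabla\ }\Omega^1\otimes_\Z\tP(S^{p-3}) \]
is exact. For $n=p+1$ the image of $D_p$ is still the kernel of $\nabla$.
\end{lettertheorem}

When $n$ is even, the condition $n\geq p+2$ holds for every summand. This gives the first two parts of the next theorem.

\begin{lettertheorem}\label{thm:B}
Let $P$ and $Q$ be polytopes in $E^n$ with $D_p(P)=D_p(Q)$ for all $p\geq 0$.
\begin{enumerate}[(i)]
\item If $n$ is even, then $P$ and $Q$ are scissors congruent.
\item If $n$ is odd, then $P\times[0,1]$ and $Q\times[0,1]$ are scissors congruent.
\item If the vertices of $P$ and $Q$ have algebraic coordinates, then $P$ and $Q$ are scissors congruent, for every $n$.
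\end{enumerate}
\end{lettertheorem}

In higher degrees the answer is different.

\begin{lettertheorem}\label{thm:C}
For $m=2$ and every $n\geq2$, the kernel of \eqref{eq:higher} surjects onto $\Omega^2\neq0$. In particular the Higher Dehn--Sydler--Jessen Conjecture is false.
\end{lettertheorem}

We do not settle Hilbert's Third Problem for arbitrary polytopes in odd dimensions $n\geq5$. Theorem \ref{thm:A} confirms the injectivity predicted there by Goncharov \cite[Conjecture 1.1]{Gon} on all summands except $\cP_{n-1}(E^n)$. What remains is exactly the question of whether the interval in Theorem \ref{thm:B}(ii) can be cancelled. We prove nothing about hyperbolic or spherical polytopes.

The proof of Theorem \ref{thm:A} has two steps. First we show that $\cP_p(E^n)$ does not depend on $n$ once $n\geq p+2$. This follows from a vanishing theorem in linear algebra (Theorem \ref{thm:vanishing}), which is the main new ingredient. Then we let $n$ go to infinity, where the relevant homology of the orthogonal groups can be computed.

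Both steps build on earlier work. Our description of $\cP_p(E^n)$, and its resolution by induced modules, go back to Lusztig \cite{Lus} and Dupont \cite{Dup82}. Dupont and Sah \cite{DS} use this framework in their homological proof of Sydler's theorem. The complex in Theorem \ref{thm:vanishing} is closely related to the sheaves on buildings of Ronan and Smith \cite{RS}. The stable calculation in Section \ref{sec:stable} belongs to the theory developed by Djament and Vespa \cite{DV} and Djament \cite{Dja}.

\subsection*{AI Declaration}
The mathematics and the text of this paper were produced by an AI system.

\section{Polytopes and cycles}\label{sec:cycles}

In this section we express $\cP_p(E^n)$ as the coinvariants of a group of cycles. All groups are discrete. Tensor products and exterior powers of real vector spaces are over $\R$ unless marked otherwise, and ``subspace'' means linear subspace.

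\subsection{Steinberg modules}
Let $W$ be a finite-dimensional real vector space. Form the exterior algebra over $\R$ on symbols $[L]$ of degree one, one for each line $L\subseteq W$, with the derivation $\partial[L]=1$. The \emph{Orlik--Solomon algebra} $\cA(W)$ is its quotient by the ideal generated by the elements $\partial([L_1]\cdots[L_k])$ for linearly dependent lines $L_1,\dots,L_k$. It decomposes as
\[ \cA(W)=\bigoplus_{S\subseteq W}\St(S), \]
where $\St(S)$ is spanned by the products of independent lines that span $S$. This summand is the Steinberg module of $S$ with real coefficients.

If $W\neq0$ then $\cA(W)$ is acyclic, since multiplication by any $[L]$ is a contraction. We will also use the standard decomposition along a hyperplane $H\subset W$,
\begin{equation}\label{eq:OS}
\cA(W)=\cA(H)\oplus\bigoplus_{L\not\subseteq H}[L]\,\cA(H),
\end{equation}
in which each summand is free of rank one over $\cA(H)$. This is a form of the Solomon--Tits basis; see also \cite[Chapter 3]{OT}.

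\subsection{The cycle groups}
Give $\Lambda W$ the grading in which $W$ has degree $-1$, and the zero differential. For $0\neq w\in W$ put $\ang w=[\R w]\otimes w\in\cA(W)\otimes\Lambda W$. This element has degree zero, and it satisfies $\partial\ang w=w$ and $\ang{\lambda w}=\lambda\ang w$.

\begin{definition}
Let $T(W)\subseteq\cA(W)\otimes\Lambda W$ be the differential graded subalgebra generated by the elements $\ang w$ and $w$. It is the direct sum, over $p\geq0$, of the complexes
\[ T^p_p(W)\to T^p_{p-1}(W)\to\cdots\to T^p_0(W),\qquad T^p_j(W)=\bigoplus_{\dim S=j}\St(S)\otimes\big(\Lambda^jS\wedge\Lambda^{p-j}W\big), \]
where $T^p_j$ has degree $j-p$. Define $Z_p(W)=\ker\big(T^p_p(W)\to T^p_{p-1}(W)\big)$.
\end{definition}

Note that $Z_0(W)=\R$, and that $Z_p(S)\subseteq Z_p(W)$ for $S\subseteq W$. For a set $A$, let $\widetilde\R[A]$ be the space of formal linear combinations of elements of $A$ whose coefficients sum to zero.

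\begin{lemma}\label{lem:recursion}
The complex $T(W)$ has homology only in degree zero. Let $H\subset W$ be a hyperplane, let $a_0\notin H$, and put $A=a_0+H$. For $p\geq1$ there is an isomorphism
\[ Z_p(W)/Z_p(H)\cong\widetilde\R[A]\otimes Z_{p-1}(H),\qquad y+\sum_{a\in A}\ang a y_a\mapsto\sum_{a\in A} a\otimes y_a, \]
where $y,y_a\in T(H)$. In particular $Z_p(W)=0$ if $p\geq1$ and $\dim W\leq p$.
\end{lemma}

\begin{proof}
By \eqref{eq:OS}, $T(W)$ is a free $T(H)$-module on $1$, $a_0$, and the elements $\ang a$ for $a\in A$. For $y\in T(H)$ we have $\partial(\ang a y)\equiv a_0y+\ang a\partial y$ modulo $T(H)$. So $T(W)/T(H)$ is the tensor product of $T(H)$ with the complex $\R[A]\to\R$ in degrees $0$ and $-1$. The homology of the latter complex is $\widetilde\R[A]$, in degree zero. All the claims follow by induction on $\dim W$.
\end{proof}

\subsection{Hadwiger invariants}
Let $S$ be an inner product space of dimension $p$, and let $\tPt(S)$ be the reduced polytope module of its unit sphere. The standard identification of $\tPt(S)$ with a twisted Steinberg module \cite{Dup01,KKMMW1}, composed with polarity, is an isomorphism $T^p_p(S)\cong\R\otimes_\Z\tPt(S)$. It is given on a basis $w_1,\dots,w_p$ by
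\begin{equation}\label{eq:cones}
\ang{w_1}\cdots\ang{w_p}\ \mapsto\ |w_1\wedge\cdots\wedge w_p|\otimes[\{x\in S: (x,w_i)\leq0\text{ for all }i\}].
\end{equation}
Each convex polytope $P\subseteq E^n$ therefore defines an element
\[ \had_p(P)=\sum_{\codim F=p}\vol(F)\otimes[\lk F]\ \in\ \bigoplus_{\dim S=p}T^p_p(S)=T^p_p(\R^n), \]
where the term for $F$ is placed in the summand $S=F^\perp$. This element lies in $Z_p(\R^n)$ by Minkowski's relation: in any face of $P$, the outer unit normals of the facets, weighted by volume, sum to zero.

The coordinates of $\had_p(P)$ are the Hadwiger invariants of $P$, and the following theorem says that they are complete and satisfy only the evident relations. Let $\Pt(E^n)$ be the group of polytopes modulo subdivision.

\begin{theorem}\label{thm:hadwiger}
The maps $\had_p$ induce an $O(n)$-equivariant isomorphism from the translation coinvariants of $\Pt(E^n)$ onto $\bigoplus_{0\leq p<n}Z_p(\R^n)$.
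\end{theorem}

Injectivity is due to Jessen and Thorup \cite{JT} and Sah \cite{Sah}, and the description of the image to Dupont \cite{Dup82} and Morelli \cite{Mor}. See \cite[Chapter 4]{Dup01}, where $Z_p(\R^n)$ appears as the homology of the Tits complex with coefficients in $(n-p)$th exterior powers.

Taking coinvariants gives the decomposition from the introduction, with
\[ \cP_p(E^n)=Z_p(\R^n)_{O(n)}. \]
This group vanishes for odd $p$, because $-1\in O(n)$ acts by $(-1)^p$. The Dehn invariant $D_p$ is the map
\[ Z_p(\R^n)_{O(n)}\to T^p_p(\R^n)_{O(n)}=\R\otimes_\Z\tP(S^{p-1}) \]
induced by the inclusion. Finally, $\had_p(P\times[0,1])=\had_p(P)$, since the links of the top and bottom faces cancel in pairs. So multiplication by the unit interval is induced by $Z_p(\R^n)\subseteq Z_p(\R^{n+1})$, and it commutes with $D_p$.

\section{A presentation of the cycle groups}\label{sec:presentation}

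We now show that $Z_p$ has generators in dimension $p+1$ and relations in dimension $p+2$. Inner products play no role until the end of the section.

\subsection{The complex of hyperplanes}
For $S\subseteq W$ let $S^\circ\subseteq W^*$ be its annihilator. For a hyperplane $H$ we abbreviate $[H^\circ]\in\cA(W^*)$ to $[H]$.

\begin{definition}
Let $C(W;Z_p)$ be the subcomplex of $\cA(W^*)\otimes Z_p(W)$ given by
\[ C_i(W;Z_p)=\bigoplus_{\codim S=i}\St(S^\circ)\otimes Z_p(S). \]
\end{definition}

Thus $C_i$ is spanned by the elements $[H_1]\cdots[H_i]\otimes z$ with $z\in Z_p(H_1\cap\dots\cap H_i)$. For $p\geq1$ it vanishes when $i>\dim W-p-1$, by Lemma \ref{lem:recursion}.

\begin{theorem}\label{thm:vanishing}
Let $p\geq1$ and $n=\dim W$. Then $H_i(C(W;Z_p))=0$ for $i<n-p-1$.
\end{theorem}

We argue by induction on $n$, for all $p$ at once. Put $d=n-p-1$. There is nothing to prove unless $d\geq1$, so assume this, and assume the theorem in all dimensions less than $n$. The plan is to show that transvections act unipotently on the homology in question. This restricts the possible weights so severely that the homology must vanish.

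\subsection{Reduction to a hyperplane}
Let $H$ be a vector space. Write $\tau_u$, for $u\in H$, for the basis of the group ring $\R[H]$. For a subspace $S\subseteq H$ let $I(S)$ be the kernel of $\R[H]\to\R[H/S]$. We have a short exact sequence of complexes of $\R[H]$-modules
\begin{equation}\label{eq:ses}
0\to J(H)\to C(H;Z_{p-1})\otimes\R[H]\to Y(H)\to0,
\end{equation}
where
\begin{align*}
J(H)&=\bigoplus_{S\subseteq H}\St(S^\circ)\otimes Z_{p-1}(S)\otimes I(S),\\
Y(H)&=\bigoplus_{S\subseteq H}\St(S^\circ)\otimes Z_{p-1}(S)\otimes\R[H/S].
\end{align*}
Let $\delta$ be the chain endomorphism of $J(H)$ that acts on the last factor by $\tau_u\mapsto\tau_{2u}$.

\begin{lemma}\label{lem:reduction}
Let $W=H\oplus\R a_0$. There is a quasi-isomorphism $C(W;Z_p)\to J(H)$. Under it, the automorphism of $W$ that fixes $H$ pointwise and sends $a_0$ to $\frac12a_0$ corresponds to $\frac12\delta$.
\end{lemma}

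\begin{proof}
Multiplication by $[H]$ contracts the subcomplex $\bigoplus_S\St(S^\circ)\otimes Z_p(S\cap H)$. Put $A=a_0+H$. By Lemma \ref{lem:recursion} the quotient complex is
\[ \bigoplus_{S\not\subseteq H}\St(S^\circ)\otimes Z_{p-1}(S\cap H)\otimes\widetilde\R[S\cap A]. \]
Restriction of functionals identifies $S^\circ$ with the annihilator of $S'=S\cap H$ in $H^*$, compatibly with $\partial$. Identify $A$ with $H$ by $a_0+u\mapsto u$. For fixed $S'$, the sets $S\cap A$ run over the cosets of $S'$, so the spaces $\widetilde\R[S\cap A]$ add up to $I(S')$. The quotient is therefore $J(H)$. The last claim follows from $\ang{\frac12a_0+u}=\frac12\ang{a_0+2u}$.
\end{proof}

\subsection{Unipotence}
Fix a decomposition $W=H\oplus\R a_0$ and write $\Gamma=\R[H]$.

\begin{lemma}\label{lem:unipotent}
For $i<d$ and $w\in H$, the operator $\tau_w-1$ is locally nilpotent on $H_i(J(H))$.
\end{lemma}

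\begin{proof}
It suffices to show that $H_i(J(H))_\fp=0$ for each prime ideal $\fp\subset\Gamma$ not containing $\tau_w-1$. The set $\{u\in H:\tau_u-1\in\fp\}$ is a subgroup. Let $S_0$ be the largest subspace that it contains. Then $w\notin S_0$, and
\begin{equation}\label{eq:support}
\R[H/S]_\fp=0\quad\text{unless } S\subseteq S_0.
\end{equation}

In particular, the subcomplex of $Y(H)$ formed by the summands with $w\in S$ localizes to zero. For the other summands, apply \eqref{eq:OS} to the hyperplane $w^\circ\subset H^*$. It gives
\[ \St(S^\circ)=\bigoplus_B[B]\,\St((S+\R w)^\circ), \]
where $B$ runs over the hyperplanes of $H$ that contain $S$ but not $w$. Identify $w^\circ$ with $B^*$ by restriction. We have $\partial([B]\alpha)=\alpha-[B]\partial\alpha$, and the term $\alpha$ belongs to a subspace containing $w$. Therefore
\begin{equation}\label{eq:local}
Y(H)_\fp\cong\bigoplus_{B\not\ni w}[B]\,Y(B)\otimes_{\R[B]}\Gamma_\fp,
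\end{equation}
where the factor $[B]$ shifts degrees up by one. Note that $\Gamma_\fp$ is flat over $\R[B]$. Also, by Lemma \ref{lem:reduction} and induction, $H_i(J(B))=0$ for $i<d-1$.

Suppose first that $p=1$. Then $H$ and $B$ are nonzero, so $C(H;Z_0)=\cA(H^*)$ and $C(B;Z_0)=\cA(B^*)$ are acyclic. By \eqref{eq:ses}, $H_i(Y(B))=0$ for $i<d$. By \eqref{eq:local}, $H_i(J(H))_\fp\cong H_{i+1}(Y(H))_\fp=0$ for $i<d$, as required.

Now let $p\geq2$. The complexes in \eqref{eq:ses} vanish above degree $d$ for $H$, and above degree $d-1$ for $B$. By induction, $C(H;Z_{p-1})$ has homology only in degree $d$, and $C(B;Z_{p-1})$ has homology only in degree $d-1$. So $Y(B)$ has homology only in degree $d-1$, generated over $\R[B]$ by the cycles $x\in C_{d-1}(B;Z_{p-1})$. By \eqref{eq:local}, $Y(H)_\fp$ has homology only in degree $d$, generated over $\Gamma_\fp$ by the elements $[B]x$. By the long exact sequence of \eqref{eq:ses}, it remains to show that each $[B]x$ is the image of a cycle in $C_d(H;Z_{p-1})$.

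Write $x=\sum_k\alpha_k\otimes z_k$, where $\alpha_k\in\cA(w^\circ)$ and $z_k\in Z_{p-1}(S_k)$ for subspaces $S_k\subseteq B$ of dimension $p$. There are finitely many subspaces $R_1,\dots,R_N\subseteq B$ of dimension $p-1$ such that every $z_k$ lies in $\sum_\nu T^{p-1}_{p-1}(R_\nu)$. For $\xi\in w^\circ$ let $g_\xi$ be the transvection $u\mapsto u+\xi(u)w$ of $H$. These satisfy $g_\xi g_{\xi'}=g_{\xi+\xi'}$, and they act trivially on $w^\circ$. Choose $\xi_\nu\in w^\circ$ vanishing on $R_\nu$, and set
\[ \tilde x=\prod_{\nu=1}^N(1-g_{\xi_\nu})\,([B]x)\in C_d(H;Z_{p-1}). \]
Since $x$ is a cycle, $\partial\tilde x=\sum_k\alpha_k\otimes\prod_\nu(1-g_{\xi_\nu})z_k$. This is zero, because the factors commute and $g_{\xi_\nu}$ fixes $R_\nu$ pointwise. So $\tilde x$ is a cycle.

Expanding the product expresses $\tilde x-[B]x$ as a sum of terms that belong to the subspaces $g_\xi S_k$, where $\xi$ is a nonempty subsum of the $\xi_\nu$. We claim that the $\xi_\nu$ can be chosen so that none of these subspaces lies in $S_0$. Since $w\notin S_0$, the condition $g_\xi S_k\subseteq S_0$ holds for at most one value of the restriction $\xi|_{S_k}$. Since $\dim R_\nu<\dim S_k$, the restriction $\xi_\nu|_{S_k}$ is not constant as $\xi_\nu$ varies. So we only have to avoid finitely many proper affine subspaces of the space of choices, which proves the claim. For such a choice, \eqref{eq:support} shows that $\tilde x$ maps to $[B]x$ in $Y(H)_\fp$.
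\end{proof}

\subsection{Weights}

\begin{lemma}\label{lem:weights}
For $i<d$, the operator $\delta$ is locally finite on $H_i(J(H))$, and its eigenvalues lie in $\{2,4,8,\dots\}$.
\end{lemma}

\begin{proof}
Let $y\in J_i(H)$ be a cycle. Choose a finite-dimensional subspace $E\subseteq C_i(H;Z_{p-1})$ and a finitely generated subgroup $\Lambda\subseteq H$ with $y\in E\otimes I_\Lambda$, where $I_\Lambda\subset\R[\Lambda]$ is the augmentation ideal. Let $N$ be the set of cycles of $J_i(H)$ that lie in $E\otimes I_\Lambda$. It is stable under $\delta$, and it is a finitely generated module over the Noetherian ring $\R[\Lambda]$.

By Lemma \ref{lem:unipotent}, the image $\overline N$ of $N$ in homology is killed by some power $I_\Lambda^k$. By the Artin--Rees lemma, $N\cap(E\otimes I_\Lambda^l)\subseteq I_\Lambda^kN$ for some $l$. So $\overline N$ is a $\delta$-equivariant subquotient of the finite-dimensional space $E\otimes I_\Lambda/I_\Lambda^l$. Finally, $\delta$ acts on $I_\Lambda^j/I_\Lambda^{j+1}$ by $2^j$, and only $j\geq1$ occurs.
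\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Choose a basis of $W$, and let $g_s$ be the automorphism that halves the $s$th basis vector and fixes the others. Let $i<d$. By Lemmas \ref{lem:reduction} and \ref{lem:weights}, each $g_s$ is locally finite on $H_i(C(W;Z_p))$, with eigenvalues in $\{1,2,4,\dots\}$. The $g_s$ commute. So if this homology group were nonzero, they would have a common eigenvector, on which $g_1\cdots g_n$ would act by a number $\geq1$. But $g_1\cdots g_n$ is the scalar $\frac12$, which acts on the whole complex by $2^{-p}<1$.
\end{proof}

\begin{corollary}\label{cor:stability}
Let $p\geq1$. Multiplication by the unit interval, $\cP_p(E^n)\to\cP_p(E^{n+1})$, is surjective for $n\geq p+1$ and bijective for $n\geq p+2$.
\end{corollary}

\begin{proof}
Let $C=C(\R^{n+1};Z_p)$ and $G=O(n+1)$. The map in question is $(C_1)_G\to(C_0)_G$. For $n\geq p+1$ we have $H_0(C)=0$, so it is surjective. For $n\geq p+2$ we also have $H_1(C)=0$, so its kernel is the image of $(C_2)_G$. That image is spanned by the classes of $[H']\otimes z-[H]\otimes z$, with $z\in Z_p(H\cap H')$. These vanish, since there is a reflection that exchanges $H$ and $H'$ and fixes their intersection pointwise.
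\end{proof}

\section{The stable homology of the orthogonal groups}\label{sec:stable}

Let $O=\bigcup_nO(n)$ and $V=\R^\infty$. In this section we compute
\[ M=\bigoplus_{b,r}M_{b,r},\qquad M_{b,r}=H_b(O;\Lambda^rV)=\operatorname*{colim}_n H_b(O(n);\Lambda^r\R^n), \]
as an algebra under orthogonal sum. Calculations of this kind are the subject of \cite{DV,Dja}, and we claim no novelty for the answer. We give a direct proof because we need the product.

\begin{lemma}\label{lem:pairing}
For $n\geq2$, the inner product induces an isomorphism $(\R^n\otimes_\Q\R^n)_{O(n)}\cong\R$. In particular $(\Lambda^2_\Q\R^n)_{O(n)}=0$.
\end{lemma}

\begin{proof}
If $v\perp w$, a reflection shows that $v\otimes w$ vanishes in the coinvariants. So the coinvariants are spanned by the tensors $ae_1\otimes be_1$. Applying the same remark to $ae_1+e_2$ and $be_1-abe_2$ shows that $ae_1\otimes be_1$ is equivalent to $e_2\otimes abe_2$.
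\end{proof}

Let $L_r=\bigoplus_\mu\R^{\otimes_\Q\mu}$, where $\mu$ runs over the partitions of $\{1,\dots,r\}$ into pairs, with one tensor factor for each pair. Taking inner products along the pairs defines an $O$-invariant map $c\colon V^{\otimes_\Q r}\to L_r$.

\begin{lemma}\label{lem:contraction}
The map $c$ induces an isomorphism $H_*(O;V^{\otimes_\Q r})\cong H_*(O;\Q)\otimes_\Q L_r$.
\end{lemma}

\begin{proof}
The orbits of $O$ on $V^N$ are classified by Gram matrices, and these are exactly the positive semidefinite $N\times N$ matrices. Each stabilizer is conjugate to a copy of $O$ that acts on all but the first few coordinates. Its inclusion into $O$ is a homology isomorphism, since on each $O(n)$ it is conjugate to the standard inclusion.

Let $X$ be the nerve of the abelian group $V^r$, so that $X_k=V^{rk}$. Let $P_k$ be the set of positive semidefinite matrices of size $rk$. Gram matrices give a simplicial map $X\to P$. By the previous paragraph and Shapiro's lemma, this map is an isomorphism on $O$-equivariant homology, where $O$ acts trivially on $P$.

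Under addition of matrices, $P$ is a connected simplicial commutative monoid, so it is equivalent to its levelwise group completion. That completion is the symmetric square of the simplicial vector space $k\mapsto\R^r\otimes\R^k$, whose homotopy is $\R^r$ in degree one. Hence the only nonzero homotopy group of $P$ is $\pi_2=\Lambda^2\R^r$, and
\[ H_*(X;\Q)=\Lambda_\Q(V^r),\qquad H_*(P;\Q)=\Sym_\Q(\Lambda^2\R^r). \]

Doubling one of the $r$ coordinates defines $r$ commuting endomorphisms of $X$ and of $P$. The part of the homology on which each of them acts by $2$ is concentrated in degree $r$. It is $V^{\otimes_\Q r}$ for $X$ and $L_r$ for $P$. Comparing the spectral sequences for equivariant homology, we find that the induced map $\gamma_r\colon V^{\otimes_\Q r}\to L_r$ is an isomorphism on $H_*(O;-)$. In particular it identifies $L_r$ with the coinvariants.

It remains to compare $\gamma_r$ with $c$. By Lemma \ref{lem:pairing}, $\gamma_2(v\otimes w)=\phi((v,w))$ for a $\Q$-linear automorphism $\phi$ of $\R$. Consider a tensor $v_1\otimes\dots\otimes v_r$ for which, for some $\mu$, vectors from different pairs are orthogonal. Gram matrices add under orthogonal sum, so $\gamma_r$ takes this tensor to the Pontryagin product
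\[ \pm\bigotimes_{\{s,t\}\in\mu}\phi((v_s,v_t)), \]
with a sign depending only on $\mu$. These products span $L_r$, so such tensors span the coinvariants. Therefore $c$ and $\gamma_r$ differ by an automorphism of $L_r$.
\end{proof}

\begin{proposition}\label{prop:M}
There is an isomorphism of algebras
\[ M\cong H_*(O;\R)\otimes\Lambda(\Omega^1\oplus\Omega^3\oplus\Omega^5\oplus\cdots), \]
where $H_b(O;\R)\subseteq M_{b,0}$ and $\Omega^i\subseteq M_{i,2}$.
\end{proposition}

\begin{proof}
Let $R=\R^{\otimes_\Q r}$. The map $c$ is $R$-linear, so by Lemma \ref{lem:contraction} it induces an $R$-linear quasi-isomorphism of bar complexes. The module $V^{\otimes_\Q r}$ is free over $R$, and its base change along the multiplication $R\to\R$ is the real tensor power $V^{\otimes r}$. Derived base change and the K\"unneth formula therefore give
\begin{align*}
H_*(O;V^{\otimes r})&\cong H_*(O;\Q)\otimes_\Q\Tor^R_*(L_r,\R)\\
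&\cong H_*(O;\R)\otimes\bigoplus_\mu\Big(\Tor_*^{\R\otimes_\Q\R}(\R,\R)\Big)^{\otimes\mu}.
\end{align*}
These isomorphisms are equivariant for the symmetric group. They also respect products, because $c(u\otimes u')=c(u)\otimes c(u')$ when $u$ and $u'$ are tensors in mutually orthogonal subspaces.

The field $\R$ is a filtered colimit of smooth $\Q$-algebras, so the Hochschild--Kostant--Rosenberg theorem identifies $\Tor_*^{\R\otimes_\Q\R}(\R,\R)$ with $\Omega^*=\Lambda^*\Omega^1$. Exchanging the two members of a pair is an algebra automorphism that acts by $-1$ on $\Omega^1$, hence by $(-1)^i$ on $\Omega^i$. Passing to the sign-isotypic part keeps the odd $i$, and leaves the free graded-commutative algebra that they generate.
\end{proof}

\section{The Dehn invariant in the stable range}\label{sec:dehn}

We now compute the colimit of the groups $\cP_p(E^n)$, and prove Theorem \ref{thm:A}.

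\subsection{The spectral sequence}
By Lemma \ref{lem:recursion}, for each $p$ and $n$ there is a spectral sequence
\begin{equation}\label{eq:ss}
E^1_{j,i}=H_i(O(n);T^p_j(\R^n))\ \Longrightarrow\ H_{i+j-p}(O(n);Z_p(\R^n)).
\end{equation}
We call $i+j-p$ the \emph{degree}. For $p<n$, the edge map $H_0(O(n);Z_p(\R^n))\to E^1_{p,0}$ is $D_p$.

The products $T(\R^n)\otimes T(\R^{n'})\to T(\R^{n+n'})$, together with the shuffle product of bar complexes, make the sum over all $p$ and $n$ into a spectral sequence of algebras. Its pages are graded-commutative, because inner automorphisms act trivially on homology. We pass to the colimit over $n$.

Define $\cH=\bigoplus_{a,j}\cH_{a,j}$, where $\cH_{a,j}=H_a(O(j);T^j_j(\R^j))$. This is the real homology of the spectral Sah algebra, and $\cH_{0,j}=\R\otimes_\Z\tP(S^{j-1})$. The module $T^p_j(\R^n)$ is induced from the module $T^j_j(\R^j)\otimes\Lambda^{p-j}\R^{n-j}$ over $O(j)\times O(n-j)$. So by Shapiro's lemma and the K\"unneth formula, multiplication is an isomorphism
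\[ E^1\cong\cH\otimes M. \]
The summand $\cH_{a,j}\otimes M_{b,r}$ lies in column $j$ of the spectral sequence for $p=j+r$, and it has degree $a+b-r$. For odd $j$ we have $\cH_{a,j}=0$, because $-1\in O(j)$ acts on the coefficients by $-1$. Hence $d^1=0$ and $E^2=\cH\otimes M$.

\begin{proposition}\label{prop:stable}
For even $p\geq2$, the map $D_p$ identifies $\operatorname{colim}_n\cP_p(E^n)$ with the kernel of $d^2\colon\cH_{0,p}\to\cH_{0,p-2}\otimes\Omega^1$.
\end{proposition}

\begin{proof}
The differential $d^2$ is a derivation that vanishes on $M$. Since $M_{0,2}=0$, it satisfies
\[ d^2(\cH_{a,j})\subseteq\bigoplus_{b\geq1}\cH_{a+1-b,\,j-2}\otimes M_{b,2}. \]
Let $d'$ be the part of $d^2$ that preserves $a$. The rest of $d^2$ lowers $a$, so $d'$ is again a derivation of square zero. Choose a basis $\{\omega_k\}$ of $M_{1,2}=\Omega^1$, and for $h\in\cH$ write
\[ d'h=\sum_k\omega_k\,\partial_k(h). \]
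The sum is finite, and each $\partial_k$ is a derivation of $\cH$ of degree zero that lowers $j$ by two. The $\partial_k$ commute, because $d'd'=0$ and the products $\omega_k\omega_l$ for $k<l$ are linearly independent in $M$.

The group $M_{1,2}$ has degree $-1$, where the abutment is zero. So it is killed by the only differential that can reach it, namely $d^2\colon\cH_{0,2}\to M_{1,2}$. Choose $x_k\in\cH_{0,2}$ with $d^2x_k=\omega_k$. Then $\partial_kx_l=\delta_{kl}$.

Put $\cH'=\bigcap_k\ker\partial_k$. In multi-index notation, the finite sum $\pi(h)=\sum_\alpha(-x)^\alpha\partial^\alpha h/\alpha!$ lies in $\cH'$, and Taylor's formula gives $h=\sum_\alpha x^\alpha\pi(\partial^\alpha h)/\alpha!$. Applying the $\partial_k$ shows that such an expansion is unique. So $\cH$ is the polynomial algebra over $\cH'$ on the $x_k$. By Proposition \ref{prop:M},
\[ E^2=\cH'\otimes M'\otimes\big(\R[x_k]_k\otimes\Lambda(\omega_k)_k\big),\qquad M'=H_*(O;\R)\otimes\Lambda(\Omega^3\oplus\Omega^5\oplus\cdots), \]
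and $d'$ is the de Rham differential on the last factor. By the Poincar\'e lemma, the homology of $d'$ is $\cH'\otimes M'$.

The generators $\Omega^i$ of $M'$ have degree $i-2>0$, so apart from its unit $M'$ lies in positive degrees. Therefore $\cH'\otimes M'$ vanishes in negative degrees, and its degree-zero part lies in the columns $j=p$. The filtration by $a$ is finite for fixed $p$ and fixed degree, so the same two statements hold for $E^3$. It follows that $E^3_{p,0}$ supports no further differentials, and that it is the whole abutment in degree zero. This group is the stated kernel.
\end{proof}

\subsection{Identifying the differential}

\begin{lemma}\label{lem:nabla}
For even $p\geq2$, the maps $d^2$ and $\nabla$ have the same kernel on $\cH_{0,p}$.
\end{lemma}

\begin{proof}
First let $p=2$. By Proposition \ref{prop:stable} and the surjectivity in Corollary \ref{cor:stability}, the kernel of $d^2$ is the set of Dehn invariants of elements of $\cP(E^3)$. By Jessen's theorem \cite{Jes68}, this set is the kernel of the map $\R\otimes_\Z\R/\pi\Z\to\Omega^1$, $\ell\otimes\theta\mapsto\ell\,d\theta$.

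For general $p$, the coproduct of Steinberg modules defines an equivariant chain map
\[ \rho\colon T^p(\R^n)\to\bigoplus_{\dim R=p-2}T^{p-2}_{p-2}(R)\otimes T^2(\R^n/R). \]
Explicitly, take a monomial $\ang{w_1}\cdots\ang{w_j}u$ with independent $w_i$ and $u\in\Lambda^{p-j}\R^n$. Then $\rho$ sums over the ways to select $p-2$ of the factors $\ang{w_i}$, lets $R$ be their span, and projects the remaining factors to $\R^n/R$.

This map is the identity in column $p-2$. In the colimit, the spectral sequence of its target is the tensor product of $\cH_{*,p-2}$ with the spectral sequence for $p=2$. So $d^2$ on $\cH_{0,p}$ is the composite
\[ \cH_{0,p}\xrightarrow{\ \rho\ }\cH_{0,p-2}\otimes\cH_{0,2}\xrightarrow{\ 1\otimes d^2\ }\cH_{0,p-2}\otimes\Omega^1. \]
Under \eqref{eq:cones}, $\rho$ takes a spherical simplex to the sum over its edges of $[\lk e]\otimes[e]$. The lemma now follows from the case $p=2$.
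\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Corollary \ref{cor:stability}, the map from $\cP_p(E^n)$ to the colimit is surjective for $n\geq p+1$ and bijective for $n\geq p+2$. Now apply Proposition \ref{prop:stable} and Lemma \ref{lem:nabla}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(i) and (ii)]
The map $D_0$ is injective on $\cP_0(E^n)=\R$. If $n$ is even, each of the other summands has $2\leq p\leq n-2$. So Theorem \ref{thm:A} gives $[P]=[Q]$ in $\cP(E^n)$. By Zylev's theorem \cite{Zyl}, this means that $P$ and $Q$ are scissors congruent. If $n$ is odd, apply this to $P\times[0,1]$ and $Q\times[0,1]$, which have the same invariants $D_p$ as $P$ and $Q$.
\end{proof}

\section{Odd dimensions}\label{sec:odd}

Let $n\geq3$ be odd and put $p=n-1$. By Theorem \ref{thm:A}, the common kernel of the volume and the Dehn invariants on $\cP(E^n)$ is the kernel of $\cP_p(E^n)\to\cP_p(E^{n+1})$. We do not know whether it vanishes for $n\geq5$. In this section we show that it contains no nonzero difference of polytopes with algebraic vertices.

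We use the following result; see \cite[Chapter XIII]{BW} and \cite{BFG}.

\begin{theorem}\label{thm:arithmetic}
Let $G$ be a simply connected, absolutely almost simple, anisotropic group over a number field $F\subset\mathbb C$, and let $E$ be a nontrivial irreducible algebraic representation of $G(\mathbb C)$. Let $\Sigma$ be a finite set of finite places, and let $\Gamma\subset G(F)$ be a $\Sigma$-arithmetic congruence subgroup. Then $H^i(\Gamma;E)=0$ for $i<\sum_{v\in\Sigma}\operatorname{rank}_{F_v}G$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}(iii)]
By Theorem \ref{thm:A} and Zylev's theorem, we only have to consider the summand $\cP_p(E^n)$ with $n=p+1\geq3$ odd. Let $k$ be the field of real algebraic numbers.

The group $G$ in Theorem \ref{thm:arithmetic} is isotropic at almost all places. So dualizing, and taking the union over $\Sigma$, gives $H_*(G(F);E^*)=0$. Apply this to $G=\mathrm{Spin}(r+1)$ and its vector representation, for $r\geq2$ even, and take the union over the number fields $F\subset k$. Since $k$ is real closed, $SO(r+1;k)$ is the quotient of $G(k)$ by $\{\pm1\}$. Moreover $\Lambda^rk^{r+1}$ is the vector representation. We obtain
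\[ H_*(O(r+1;k);\Lambda^rk^{r+1})=0. \]
For odd $r$ the same group vanishes because $-1$ acts by $-1$.

The definitions of $T$ and $Z_p$, Lemma \ref{lem:recursion}, and the spectral sequence \eqref{eq:ss} all make sense with $k$ in place of $\R$. For $n=p+1$, column $j<p$ has the above homology as a tensor factor, with $r=p-j$. So these columns vanish, and the map
\[ Z_p(k^n)_{O(n;k)}\to T^p_p(k^n)_{O(n;k)} \]
is an isomorphism.

Since $P$ and $Q$ have algebraic vertices, $\had_p(P)-\had_p(Q)$ comes from a cycle $z\in Z_p(k^n)$. By hypothesis, $z$ vanishes in $T^p_p(\R^n)_{O(n)}$. This is witnessed by a finite linear combination of defining relations. The vectors, matrices, and coefficients in that combination form a real solution of a finite system of polynomial equations and inequalities over $k$. By Tarski's transfer principle the system has a solution in $k$. So $z$ vanishes in $T^p_p(k^n)_{O(n;k)}$, hence in $Z_p(k^n)_{O(n;k)}$, and hence in $\cP_p(E^n)$.
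\end{proof}

\section{The higher Dehn--Sydler--Jessen conjecture}\label{sec:higher}

Finally we prove Theorem \ref{thm:C}. This section uses only Lemma \ref{lem:pairing} from the preceding ones. Fix $n\geq2$ and write $G=I(E^n)$.

By \cite{Mal} we have $K_m(E^n)\cong H_m(G;\Pt(E^n))$. In these terms, \eqref{eq:higher} is induced by the Dehn invariant of polytope modules \cite[Sections 3 and 10]{KKMMW2}, followed by the volume homomorphism on coefficients \cite[Theorem 1.3]{BGMMZ}.

\subsection{An eigenspace in the kernel}
Dilation by $2$ normalizes $G$ and acts on $\Pt(E^n)$, so it acts on $K_m(E^n)$.

\begin{lemma}\label{lem:eigenspace}
The $2^{n+2}$-eigenspace of the dilation on $K_2(E^n)$ lies in the kernel of \eqref{eq:higher}.
\end{lemma}

\begin{proof}
The map \eqref{eq:higher} commutes with the dilation. On the target, the dilation acts trivially on the spherical factor. It acts on $H_i(I(E^{n-c});\R)$ by conjugation on the group and by $2^{n-c}$ on the coefficients. By the Hochschild--Serre spectral sequence, this homology group has a finite filtration by subquotients of the groups
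\[ H_{i-b}(O(n-c);\Lambda^b_\Q\R^{n-c})\otimes_\Q\R, \]
on which the dilation acts by $2^{n-c+b}$. Since $b\leq i\leq2$, the eigenvalue $2^{n+2}$ requires $c=0$ and $b=i=2$. The corresponding group is zero by Lemma \ref{lem:pairing}.
\end{proof}

\subsection{A cocycle with values in $2$-forms}
For $v,w\in\R^n$ put $\beta(v,w)=\sum_idv_i\wedge dw_i\in\Omega^2$. This form is $\Q$-bilinear and alternating. Its exterior product with the determinant is an alternating $\Q$-multilinear map
\[ \kappa=\det\wedge\,\beta\colon\Lambda^{n+2}_\Q\R^n\to\Omega^2. \]

\begin{lemma}\label{lem:kappa}
The map $\kappa$ is surjective, and it vanishes on tuples that lie in a hyperplane. For $g\in O(n)$ we have $\kappa\circ g=\det(g)\,\kappa$.
\end{lemma}

\begin{proof}
The first claim follows from
\[ \kappa(e_1,\lambda e_2,e_3,\dots,e_n,se_1,s'e_1)=\lambda\,ds\wedge ds', \]
and the second is clear. For the third, put $\theta=g^{-1}dg$, so that $d(gv)=g(dv+\theta v)$. As $g$ is orthogonal,
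\[ \beta(gv,gw)-\beta(v,w)=\sum_i\big((\theta v)_i\wedge dw_i+dv_i\wedge(\theta w)_i+(\theta v)_i\wedge(\theta w)_i\big). \]
Each of the three terms is $\R$-linear in $v$ or in $w$. Its product with the determinant is thus $\R$-linear in $n+1$ vectors of $\R^n$, and so vanishes after antisymmetrization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $C$ be the integral chain complex of ordered tuples of points in $E^n$, and let $C'$ be the subcomplex of tuples that lie in an affine hyperplane. Twist both by the orientation character of $G$. Then $C/C'$ has homology only in degree $n$, where it is $\Pt(E^n)$; see \cite[Chapter 2]{Dup01} or \cite[Section 2]{Mal}. Hence
\[ K_2(E^n)\cong H_{n+2}(G;C/C'). \]
Over the translation subgroup, $C$ is the standard free resolution of $\Z$. So we get a map
\[ \iota\colon\Lambda^{n+2}_\Q\R^n=H_{n+2}(\R^n;C)\to H_{n+2}(G;C/C')\cong K_2(E^n). \]
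It commutes with the dilation, so by Lemma \ref{lem:eigenspace} its image lies in the kernel of \eqref{eq:higher}.

Since $\kappa$ is alternating and multilinear, the function
\[ (x_0,\dots,x_{n+2})\mapsto\kappa(x_1-x_0,\dots,x_{n+2}-x_0) \]
is a cocycle on $C$. By Lemma \ref{lem:kappa} it is $G$-invariant and vanishes on $C'$. It therefore defines a homomorphism $K_2(E^n)\to\Omega^2$. The composite of this homomorphism with $\iota$ is $\pm(n+2)!\,\kappa$, which is surjective. Finally, $\Omega^2\neq0$, because $ds\wedge ds'\neq0$ whenever $s$ and $s'$ are algebraically independent.
\end{proof}

\begin{remark}
For $n=2$ these classes have weight four under dilation. So Theorem \ref{thm:C} is consistent with the injectivity on the weight-two summands, due to Liu and Malkiewich, that is announced in \cite{KKMMW2}.
\end{remark}

\begin{thebibliography}{KKMMW26}

\bibitem[BFG94]{BFG} D. Blasius, J. Franke, and F. Grunewald, \emph{Cohomology of $S$-arithmetic subgroups in the number field case}, Invent. Math. 116 (1994), 75--93.

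\bibitem[BGMMZ24]{BGMMZ} A. M. Bohmann, T. Gerhardt, C. Malkiewich, M. Merling, and I. Zakharevich, \emph{A trace map on higher scissors congruence groups}, Int. Math. Res. Not. (2024); arXiv:2303.08172.

\bibitem[BW80]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, Ann. of Math. Stud. 94, Princeton University Press, 1980.

\bibitem[Dja12]{Dja} A. Djament, \emph{Sur l'homologie des groupes unitaires \`a coefficients polynomiaux}, J. K-Theory 10 (2012), 87--139.

\bibitem[DV10]{DV} A. Djament and C. Vespa, \emph{Sur l'homologie des groupes orthogonaux et symplectiques \`a coefficients tordus}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 395--459.

\bibitem[Dup82]{Dup82} J. L. Dupont, \emph{Algebra of polytopes and homology of flag complexes}, Osaka J. Math. 19 (1982), 599--641.

\bibitem[Dup01]{Dup01} J. L. Dupont, \emph{Scissors congruences, group homology and characteristic classes}, Nankai Tracts in Mathematics 1, World Scientific, 2001.

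\bibitem[DS90]{DS} J. L. Dupont and C.-H. Sah, \emph{Homology of Euclidean groups of motions made discrete and Euclidean scissors congruences}, Acta Math. 164 (1990), 1--27.

\bibitem[Gon04]{Gon} A. B. Goncharov, \emph{Euclidean scissor congruence groups and mixed Tate motives over dual numbers}, arXiv:math/0401354.

\bibitem[Jes68]{Jes68} B. Jessen, \emph{The algebra of polyhedra and the Dehn--Sydler theorem}, Math. Scand. 22 (1968), 241--256.

\bibitem[Jes72]{Jes72} B. Jessen, \emph{Zur Algebra der Polytope}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1972), 47--53.

\bibitem[JT78]{JT} B. Jessen and A. Thorup, \emph{The algebra of polytopes in affine spaces}, Math. Scand. 43 (1978), 211--240.

\bibitem[KKMMW25]{KKMMW1} I. Klang, J. Kuijper, C. Malkiewich, D. Mehrle, and T. Wittich, \emph{Higher spherical scissors congruence I: Hopf algebra}, arXiv:2509.18009.

\bibitem[KKMMW26]{KKMMW2} I. Klang, J. Kuijper, C. Malkiewich, D. Mehrle, and T. Wittich, \emph{Higher spherical scissors congruence II: Comodules}, arXiv preprint, October 2026.

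\bibitem[Lus74]{Lus} G. Lusztig, \emph{The discrete series of $GL_n$ over a finite field}, Ann. of Math. Stud. 81, Princeton University Press, 1974.

\bibitem[Mal22]{Mal} C. Malkiewich, \emph{On higher scissors congruence}, arXiv:2210.08082.

\bibitem[Mor93]{Mor} R. Morelli, \emph{Translation scissors congruence}, Adv. Math. 100 (1993), 1--27.

\bibitem[OT92]{OT} P. Orlik and H. Terao, \emph{Arrangements of hyperplanes}, Grundlehren Math. Wiss. 300, Springer, 1992.

\bibitem[RS85]{RS} M. A. Ronan and S. D. Smith, \emph{Sheaves on buildings and modular representations of Chevalley groups}, J. Algebra 96 (1985), 319--346.

\bibitem[Sah79]{Sah} C.-H. Sah, \emph{Hilbert's third problem: scissors congruence}, Research Notes in Mathematics 33, Pitman, 1979.

\bibitem[Syd65]{Syd} J.-P. Sydler, \emph{Conditions n\'ecessaires et suffisantes pour l'\'equivalence des poly\`edres de l'espace euclidien \`a trois dimensions}, Comment. Math. Helv. 40 (1965), 43--80.

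\bibitem[Zyl65]{Zyl} V. B. Zylev, \emph{On the equi-dissectability of two equi-completable polytopes}, Dokl. Akad. Nauk SSSR 161 (1965).

\end{thebibliography}

\end{document}
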